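\documentclass[11pt,letterpaper]{amsart}
\usepackage[top=3.75cm, bottom=3cm, left=3cm, right=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand\cA{\mathcal{A}}
\newcommand\cE{\mathcal{E}}
\newcommand\cI{\mathcal{I}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\cW{\mathcal{W}}
\newcommand\cX{\mathcal{X}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\CC{\mathbb{C}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\fm{\mathfrak{m}}
\newcommand\tL{\widetilde{\Lambda}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
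\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ch}{ch}

\title[Hodge isometries in different dimensions]{Hodge isometries between hyper-K\"ahler varieties of $K3^{[n]}$-type of different dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every rational Hodge isometry between the transcendental lattices of two projective hyper-K\"ahler varieties, of $K3^{[n]}$-type and of $K3^{[m]}$-type, is algebraic. There is no condition on $n$, $m$ or the Picard numbers. The cycles come from deforming a non-compact Lagrangian correspondence between three moduli spaces of stable objects.

As consequences, we obtain the Hodge conjecture for products of such varieties with isometric transcendental Hodge structures of CM type, and for the squares of further $K3$ surfaces with real multiplication.
\end{abstract}
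\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
All varieties in this paper are defined over $\CC$. Hyper-K\"ahler \emph{varieties} are projective, and $K3$ surfaces count as varieties of $K3^{[1]}$-type.

A variety $X$ of $K3^{[n]}$-type is expected to be a moduli space of objects in a $K3$ category which depends only on the Markman--Mukai lattice $L(X)$. Zhang \cite{Zhang} made this expectation precise and derived from it a conjecture on twisted derived categories, which he proved in many cases. For cubic fourfolds, Guo and Zhang \cite{GZ} have shown that the lattice does determine the category.

The lattice $L(X)$ does not remember the dimension of $X$, and a single $K3$ category has moduli spaces of infinitely many dimensions. Varieties of \emph{different} dimensions with the same Markman--Mukai lattice should therefore be related by an algebraic cycle. The Hodge conjecture predicts this as soon as the lattices are rationally Hodge isometric. Let
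\[T(X)=\NS(X)^\perp\subset H^2(X,\QQ)\]
be the rational transcendental lattice, with its Beauville--Bogomolov--Fujiki (BBF) form. We call a linear map $T(X)\to T(Y)$ \emph{algebraic} if it is induced by an algebraic cycle on $X\times Y$ with rational coefficients. Our main result confirms the prediction.

\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be hyper-K\"ahler varieties of $K3^{[n]}$-type and $K3^{[m]}$-type, where $n,m\geq 1$ are arbitrary. Then every Hodge isometry
\[f:T(X)\longrightarrow T(Y)\]
is algebraic. Equivalently, the Hodge class in $H^4(X\times Y,\QQ)$ defined by $f$ is algebraic.
\end{theorem}

For $n=m=1$ this is Shafarevich's conjecture. After work of Mukai and Nikulin, it was proved by Buskin \cite{Buskin} and again by Huybrechts \cite{HuyMot}. Markman \cite{M24} proved the case $n=m$ with his projectively hyperholomorphic bundles, and we use his theorem; see \cite{MSY} for its motivic refinements. The closest earlier result in unequal dimensions is due to O'Grady \cite{OG}. Using moduli of projective bundles on fourfolds, he treats isometries of the whole of $H^2$ between the types $K3^{[a^2+1]}$ and $K3^{[b^2+1]}$.

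If $T(X)$ is Hodge isometric to the transcendental lattice of a $K3$ surface, Theorem \ref{thm:main} follows from Markman's theorem by comparing $X$ and $Y$ with moduli spaces of sheaves on that surface. The difficulty is that there is usually no such surface. Suppose that $n\geq 2$ and that $\NS(X)$ is generated by a class of square $2d$, as for the very general member of any locally complete polarized family. Then $T(X)$ has rank $22$, which is too large for a projective $K3$ surface. By Witt's theorem and the surjectivity of the period map, $X$ has a partner $Y$ as in the theorem precisely for those $m\geq 2$ of the form
\[m-1=(n-1)a^2+db^2,\qquad a,b\in\QQ .\]
The full spaces $H^2(X,\QQ)$ and $H^2(Y,\QQ)$, on the other hand, can be isometric only when $(n-1)(m-1)$ is a square.

Theorem \ref{thm:main} shows that the Hodge conjecture for all powers of $X$ is a property of $T(X)$ and its quadratic form alone.

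\begin{corollary}\label{cor:products}
Let $X_1,\dots,X_r$ be varieties of types $K3^{[n_1]},\dots,K3^{[n_r]}$ such that the $T(X_i)$ are pairwise Hodge isometric.
\begin{enumerate}
\item If the Hodge conjecture holds for all powers of $X_1$, then it holds for $X_1\times\dots\times X_r$.
\item If $\End_{\mathrm{Hdg}}T(X_1)$ is a CM field, then the Hodge conjecture holds for $X_1\times\dots\times X_r$.
\end{enumerate}
\end{corollary}

The freedom to change the dimension is useful even for $K3$ surfaces. A \emph{Hodge similarity of multiplier $\mu$} is an isomorphism of Hodge structures which multiplies the quadratic form by $\mu$. Varesco \cite{Varesco} obtained algebraic similarities from symplectic automorphisms of $K3$ surfaces of orders $2$ and $3$, whose invariant lattices have ranks $14$ and $10$. Applying his idea in a dimension adapted to $T(X)$ enlarges these lattices by a hyperbolic plane, to
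\[\Lambda_2=U^{\oplus 4}\oplus E_8(-2),\qquad \Lambda_3=U^{\oplus 2}\oplus U(3)^{\oplus 2}\oplus A_2(-1)^{\oplus 2}.\]

\begin{theorem}\label{thm:similarity}
Let $X,Y$ be as in Theorem \ref{thm:main} and let $p\in\{2,3\}$. If $T(X)$ embeds isometrically in $\Lambda_p\otimes\QQ$, then every Hodge similarity $T(X)\to T(Y)$ of multiplier $p$ is algebraic. Such an embedding always exists if $\dim T(X)\leq 13$ for $p=2$, or $\dim T(X)\leq 9$ for $p=3$.
\end{theorem}

\begin{corollary}\label{cor:RM}
Let $S$ be a projective $K3$ surface of Picard number $\rho$, and let $K=\End_{\mathrm{Hdg}}T(S)$. The Hodge conjecture holds for $S\times S$ if $K=\QQ(\sqrt2)$ and $\rho\geq 10$, or if $K$ is $\QQ(\sqrt3)$ or $\QQ(\sqrt6)$ and $\rho\geq 14$.
\end{corollary}

The proof of Theorem \ref{thm:main} does not require a $K3$ category for $X$. We start from moduli spaces $M_1,M_2,M_3$ of stable objects on an auxiliary twisted $K3$ surface, whose Mukai vectors $v_1$, $v_2$, $v_1+v_2$ span a positive definite lattice of rank two. Extensions
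\[0\longrightarrow E_1\longrightarrow E_3\longrightarrow E_2\longrightarrow 0\]
with $\Hom(E_1,E_2)=0$ form a Lagrangian submanifold $W\subset M_1\times M_2\times M_3$. This is modelled on Voisin's rational map from pairs of lines to twisted cubics on a cubic fourfold \cite{VoisinCo}. The manifold $W$ need not be compact, but we show that it still deforms to all orders along a $20$-dimensional family of triples. It contains a compact submanifold which sees the transcendental cohomology, and this submanifold deforms to the nearby fibres. A small open set of periods suffices, because the rational orthogonal group has dense orbits and Markman's theorem applies along each of them.

Our results concern cycle classes in rational cohomology. We do not obtain isomorphisms of Chow motives, and we do not prove the algebraicity of Hodge similarities in general.

\section{Algebraic maps between transcendental lattices}\label{sec:prelim}
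In this section we collect the formal properties of algebraic maps and the lattice theory that we need. We write $q$ for BBF forms and $\sigma_X$ for a symplectic form on $X$.

\subsection{The rational Markman--Mukai lattice}
Let $X$ be a variety of $K3^{[n]}$-type. The space $T(X)$ is the smallest rational subspace of $H^2(X,\QQ)$ whose complexification contains $\sigma_X$. It is nondegenerate and has two positive directions. For $n\geq 2$, the Markman--Mukai lattice
\[L(X)\cong\tL:=U^{\oplus 4}\oplus E_8(-1)^{\oplus 2}\]
contains $H^2(X,\ZZ)$ as the orthogonal complement of a vector $v_X$ of square $2n-2$; see \cite[Section 9]{MSurvey}. The orthogonal complement
\[N(X):=T(X)^\perp=\NS(X)_\QQ\oplus\QQ v_X\subset L(X)_\QQ\]
also has two positive directions.

For a nondegenerate rational quadratic space $V$, the group $O(V)$ is dense in $O(V_\RR)$. Indeed, $O(V_\RR)$ is generated by reflections, and these are limits of rational reflections. Put
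\[\Omega_V=\{[\omega]\in\PP(V_\CC)\mid (\omega,\omega)=0,\ (\omega,\bar\omega)>0\}.\]

\begin{lemma}\label{lem:dense}
Suppose that $T(X)$ embeds isometrically in $V$. Then the points $[\iota(\sigma_X)]$, where $\iota:T(X)\to V$ runs over all isometric embeddings, are dense in $\Omega_V$.
\end{lemma}
\begin{proof}
The domain $\Omega_V$ is the space of oriented positive planes in $V_\RR$. By Witt's theorem $O(V_\RR)$ acts transitively on it, so every $O(V)$-orbit is dense.
\end{proof}

\subsection{A criterion of algebraicity}
Let $h$ be an ample class on $X$. The Fujiki relation gives a constant $c_h\in\QQ_{>0}$ such that
\begin{equation}\label{eq:fujiki}
\int_X x\,y\,h^{2n-2}=c_h\,q(x,y)\qquad\text{for all }x,y\in H^2(X,\QQ)\text{ with }q(x,h)=0.
\end{equation}
Charles and Markman \cite{CM} proved the Lefschetz standard conjecture for $X$. Hence the K\"unneth projectors of $X$ and the inverse of $h^{2n-2}:H^2(X,\QQ)\to H^{4n-2}(X,\QQ)$ are algebraic. The curve classes $Dh^{2n-2}$ with $D\in\NS(X)$ annihilate $T(X)$ and span the dual of $\NS(X)_\QQ$. So the projector of $H^2(X,\QQ)$ onto $\NS(X)_\QQ$ is algebraic, and therefore so is the projector onto $T(X)$.

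\begin{lemma}\label{lem:criterion}
Let $X,Y$ be as in Theorem \ref{thm:main}. For a linear map $f:T(X)\to T(Y)$, the following are equivalent.
\begin{enumerate}
\item The map $f$ is algebraic.
\item There is an algebraic class $\zeta$ on $X\times Y$ such that
\[\int_{X\times Y}\zeta\cdot(x\otimes y)=q(f(x),y)\qquad\text{for all }x\in T(X),\ y\in T(Y).\]
\item The tensor $\tau_f\in T(X)\otimes T(Y)\subset H^4(X\times Y,\QQ)$ which corresponds to $f$ under $q$ is an algebraic class.
\end{enumerate}
In particular, the inverse of an algebraic isometry is algebraic.
\end{lemma}
\begin{proof}
Choose ample classes $h$ on $X$ and $h'$ on $Y$. If $\Gamma$ induces $f$, then by \eqref{eq:fujiki} a rational multiple of $\Gamma\cdot h'^{\,2m-2}$ satisfies (2). Given $\zeta$, take its K\"unneth component in $H^{4n-2}(X)\otimes H^{4m-2}(Y)$, apply the two inverse Lefschetz maps, and project to $T(X)\otimes T(Y)$. The result is algebraic, and by \eqref{eq:fujiki} it is a nonzero multiple of $\tau_f$. If $\tau_f$ is algebraic, then a multiple of $\tau_f\cdot h^{2n-2}$ induces $f$. Finally, if $f$ is an isometry, then $\tau_{f^{-1}}$ is the transpose of $\tau_f$.
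\end{proof}

\subsection{Linked varieties}
The case of equal dimensions is the following theorem.

\begin{theorem}[\cite{Buskin,M24}]\label{thm:markman}
If $X$ and $X'$ are varieties of $K3^{[n]}$-type for the same $n$, then every Hodge isometry $H^2(X,\QQ)\to H^2(X',\QQ)$ is induced by an algebraic cycle.
\end{theorem}

By Witt's theorem, a Hodge isometry $T(X)\to T(X')$ extends to a Hodge isometry of $H^2$. So it is algebraic as well.

\begin{definition}
Two varieties $X,Y$ as in Theorem \ref{thm:main} are \emph{linked} if there is an algebraic Hodge isometry $T(X)\to T(Y)$.
\end{definition}

By Lemma \ref{lem:criterion}, this is an equivalence relation. Two Hodge isometries $T(X)\to T(Y)$ differ by a Hodge isometry of $T(X)$. Hence, by Theorem \ref{thm:markman}, \emph{all} Hodge isometries between the transcendental lattices of linked varieties are algebraic.

\section{Deformations of open Lagrangian submanifolds}\label{sec:lagrangian}
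Voisin \cite{VoisinLag} proved that a compact Lagrangian submanifold of a hyper-K\"ahler manifold deforms as long as the class of the symplectic form restricts to zero on it. In this section we give a version of her theorem in which compactness is replaced by the vanishing of $H^1(\cO)$. We work with complex analytic spaces.

\subsection{Infinitesimal extensions}
Let $(A,\fm)$ be a local Artin $\CC$-algebra, and let $I\subset A$ be an ideal with $I\subset\fm$ and $\fm I=0$. Let $\cX$ be a complex space which is smooth over $A$, with central fibre $X_0$, and let $\sigma$ be a closed nondegenerate relative $2$-form on $\cX$. The relative de Rham complex resolves the constant sheaf $A$, so $\sigma$ has a class $[\sigma]\in H^2(X_0,A)$. We call a closed subspace \emph{Lagrangian} if it is smooth over the base, has half the relative dimension, and $\sigma$ pulls back to zero on it.

\begin{lemma}\label{lem:small}
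Let $\cW'\subset\cX\otimes_AA/I$ be Lagrangian, with central fibre $W$. Assume that $H^1(W,\cO_W)=0$ and that $[\sigma]$ restricts to zero in $H^2(W,A)$. Then $\cW'$ extends to a Lagrangian subspace of $\cX$.
\end{lemma}
\begin{proof}
All sheaves below are restricted to $W$, so sections are germs along $W$. We refine open covers whenever necessary.

\smallskip
\noindent{\it Step 1: the obstruction.}
Smooth extensions of $\cW'$ exist locally and form a torsor under $I\otimes N_{W/X_0}$. Contraction with $\sigma$ identifies this sheaf with $I\otimes\Omega^1_W$. The pull-back of $\sigma$ to an extension is a closed section of $I\otimes\Omega^2_W$. By Cartan's formula, moving the extension by $\eta\in I\otimes\Omega^1_W$ changes this section by $d\eta$. Thus Lagrangian extensions exist locally and form a torsor under the sheaf $I\otimes\Omega^1_{W,\mathrm{cl}}$ of closed forms. Let $o\in H^1(W,I\otimes\Omega^1_{W,\mathrm{cl}})$ be the class of this torsor, and consider the sequence
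\[0\longrightarrow I\longrightarrow I\otimes\cO_W\xrightarrow{\ d\ }I\otimes\Omega^1_{W,\mathrm{cl}}\longrightarrow 0.\]
Since $H^1(W,\cO_W)=0$, the connecting map
\[\partial:H^1(W,I\otimes\Omega^1_{W,\mathrm{cl}})\longrightarrow H^2(W,I)\subset H^2(W,A)\]
is injective. It therefore suffices to prove that $\partial o=\pm[\sigma]|_W$.

\smallskip
\noindent{\it Step 2: local primitives.}
Choose local Lagrangian extensions $\cW_a$, with ideal sheaves $\cI_a$. On overlaps, $\cW_b$ is obtained by moving $\cW_a$ along a vector field $\xi_{ab}\in I\otimes T_{X_0}$, and the forms $\eta_{ab}=(\iota_{\xi_{ab}}\sigma)|_W$ represent $o$.

Locally $\sigma=d\lambda_a$ with $\lambda_a\in\cI_a\cdot\Omega^1_{\cX/A}$. To see this, start with any primitive. Its pull-back to $\cW_a$ is closed, and becomes zero after we subtract an exact form. The primitive is then congruent to $\sum s_j\,dy_j$ modulo $\cI_a\cdot\Omega^1_{\cX/A}$, with $y_j\in\cI_a$, and we subtract $d(\sum s_jy_j)$.

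Write $\lambda_a-\lambda_b=dg_{ab}$. The function $g_{ab}$ is locally constant on $\cW'$, and we normalize it to vanish there. The cocycle $g_{bc}-g_{ac}+g_{ab}$ is locally constant with values in $A$, and it represents $\pm[\sigma]|_W$.

\smallskip
\noindent{\it Step 3: comparison.}
The restriction of $g_{ab}$ to a local extension of $\cW'$ is a section $h_{ab}$ of $I\otimes\cO_W$. It does not depend on the extension. Indeed, moving the extension along $\xi\in I\otimes T_{X_0}$ changes it by $\iota_\xi(\lambda_a-\lambda_b)$, and modulo $\fm$ both $\lambda_a$ and $\lambda_b$ vanish at every point of $W$. Computing on $\cW_b$, we get
\[dh_{ab}=\lambda_a|_{\cW_b}=\bigl(\iota_{\xi_{ab}}\sigma+d\,\iota_{\xi_{ab}}\lambda_a\bigr)\big|_W=\eta_{ab}.\]
Hence $\partial o$ is represented by $h_{bc}-h_{ac}+h_{ab}$. Restricting all three functions to the same extension shows that this equals $g_{bc}-g_{ac}+g_{ab}$.
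\end{proof}

\subsection{Compact slices}
A formal deformation of a non-compact submanifold need not converge. We only use its compact slices.

\begin{proposition}\label{prop:slice}
Let $\cX\to D$ be a smooth projective family over a polydisc centred at $0$, with a relative holomorphic symplectic form $\sigma=(\sigma_t)_{t\in D}$. Let $W\subset X_0$ be a locally closed Lagrangian submanifold such that
\begin{enumerate}
\item $H^1(W,\cO_W)=0$;
\item for all $t\in D$, the class $[\sigma_t]\in H^2(X_t,\CC)=H^2(X_0,\CC)$ restricts to zero on $W$.
\end{enumerate}
Let $\cZ\subset\cX$ be a closed submanifold, smooth over $D$, whose central fibre meets $W$ transversally in a compact manifold $V_0$. Then, after shrinking $D$, the manifold $V_0$ extends to a smooth proper family of submanifolds $V_t\subset X_t$.
\end{proposition}
\begin{proof}
Let $A_r=\cO_{D,0}/\fm^{r+1}$, and let $\cX_r,\cZ_r$ be the base changes to $A_r$. The class of $\sigma|_{\cX_r}$ in $H^2(X_0,\CC)\otimes A_r$ is the $r$-jet of the function $t\mapsto[\sigma_t]$. By (2), it restricts to zero on $W$. We apply Lemma \ref{lem:small} repeatedly on an open subset of $X_0$ in which $W$ is closed. This gives compatible locally closed subspaces $\cW_r\subset\cX_r$ which are smooth over $A_r$ and extend $W$.

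By transversality, $\cW_r\cap\cZ_r$ is smooth over $A_r$. Its underlying space $V_0$ is compact, so it is closed in $\cX_r$. These subspaces define a formal section, through the point $[V_0]$, of the relative Douady space of $\cX$ over $D$. By Artin's approximation theorem \cite{Artin}, there is a convergent section through the same point. The corresponding flat family is smooth near $0$ because $V_0$ is smooth.
\end{proof}

\section{Cycles via extensions of stable objects}\label{sec:extensions}
In this section we prove Theorem \ref{thm:main}. Let $P$ be an even positive definite lattice with a basis $v_1,v_2$ such that
\[k:=(v_1,v_2)\geq 2.\]
Put $v_3=v_1+v_2$ and $n_i=v_i^2/2+1$. Then $n_i\geq2$ and
\begin{equation}\label{eq:n3}
n_3=n_1+n_2+k-1.
\end{equation}
Let $e_j,f_j$ be isotropic bases of the four copies of $U$ in $\tL$, with $(e_j,f_j)=1$. We embed $P$ primitively in $\tL$ by
\[v_1\mapsto e_1+(n_1-1)f_1,\qquad v_2\mapsto kf_1+e_2+(n_2-1)f_2.\]
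Its orthogonal complement $P^\perp$ has signature $(2,20)$. Most of the section is devoted to the following statement.

\begin{theorem}\label{thm:link}
Let $X$ be a variety of $K3^{[n]}$-type such that $T(X)$ embeds isometrically in $P^\perp_\QQ$. Then there are pairwise linked varieties $X_1,X_2,X_3$, with $X_i$ of $K3^{[n_i]}$-type, whose transcendental lattices are Hodge isometric to $T(X)$.
\end{theorem}

\subsection{An auxiliary twisted $K3$ surface}
Let $s=e_3-4(n_1-1)f_3$, so that $s^2=-4v_1^2$. The sublattice
\[N=P\oplus\ZZ s\subset\tL\]
is primitive of signature $(2,1)$. A very general period $\omega_0\in N^\perp\otimes\CC$ defines a Hodge structure on $\tL$ whose lattice of integral $(1,1)$-classes is $N$. The isotropic vectors $2v_1\pm s$ span a rescaled hyperbolic plane in $N$. By \cite[Lemma 2.6]{HuyCubic}, this Hodge lattice is therefore the Mukai lattice $\widetilde H(S,\alpha,\ZZ)$ of a twisted $K3$ surface $(S,\alpha)$. The surface is projective since $N$ has two positive directions.

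Let $\Omega\in P_\CC$ be a vector whose real and imaginary parts form an orthonormal basis of $P_\RR$. The lattice $\Omega^\perp\cap N=\ZZ s$ contains no class of square $-2$. We may thus apply Bridgeland's covering theorem \cite{Bridgeland}, which holds in the twisted case by \cite{HMS}. After replacing $\Omega$ by $\bar\Omega$ if necessary, it gives a stability condition $\tau$ in the distinguished component for $D^b(S,\alpha)$ with central charge $Z=(\Omega,-)$. Since $Z(s)=0$, the image
\begin{equation}\label{eq:image}
Z(N)=\ZZ\, Z(v_1)\oplus\ZZ\, Z(v_2)
\end{equation}
is a lattice in $\CC$.

Let $u\in P$ be primitive. Then $Z(u)$ is primitive in \eqref{eq:image}. So there is no strictly semistable object of class $u$, and $\tau$ is generic for $u$. We use the following results of Bayer--Macr\`i and Yoshioka \cite{BMproj,BMmmp,Yoshioka}.
\begin{itemize}
\item The moduli space $M(u)$ of $\tau$-stable objects of class $u$ and fixed phase is a hyper-K\"ahler variety of $K3^{[u^2/2+1]}$-type. It carries a universal family twisted by a Brauer class on $M(u)$.
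\item The Mukai map $\theta_u:u^\perp\to H^2(M(u),\ZZ)$ is a Hodge isometry. Suppose that $g:Q\to M(u)$ classifies a family $\cE$, with Mukai vector $v(\cE)\in\tL\otimes H^*(Q,\QQ)$. Then $g^*\theta_u(y)$ is the component of $(y,v(\cE))$ in $H^2(Q,\QQ)$, up to a sign fixed by convention.
\item The class $\theta_u(\operatorname{Im}(-\Omega/Z(u)))$ is ample. As $\Omega\in P_\CC$, it follows that the rank one lattice $\theta_u(P\cap u^\perp)$ contains an ample class.
\end{itemize}
Let $\sigma_u$ be the symplectic form on $M(u)$ of class $\theta_u(\omega_0)$. For $u=v_i$ we write $M_i,\theta_i,\sigma_i$, and we fix an ample class $\ell_i\in\theta_i(P\cap v_i^\perp)$.

\begin{lemma}\label{lem:additive}
Let $u_1,u_2$ and $u_3=u_1+u_2$ be primitive vectors of $P$, and let $Q$ be a smooth variety. Let $\cE_1\to\cE_3\to\cE_2$ be an exact triangle of families of stable objects over $Q$, with classifying maps $g_i:Q\to M(u_i)$. Then
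\[g_3^*\theta_{u_3}(y)=g_1^*\theta_{u_1}(y)+g_2^*\theta_{u_2}(y)\qquad\text{for all }y\in P^\perp_\CC,\]
and $g_3^*\sigma_{u_3}=g_1^*\sigma_{u_1}+g_2^*\sigma_{u_2}$ as $2$-forms on $Q$.
\end{lemma}
\begin{proof}
The first identity is the additivity of the Mukai vector. For $y=\omega_0$, it gives the second identity in $H^2(Q,\CC)$. The maps $g_i$ extend to a smooth compactification of $Q$ with normal crossing boundary. Holomorphic $2$-forms on such a compactification inject into $H^2(Q,\CC)$ by \cite{Deligne}, so the identity holds for the forms.
\end{proof}

\subsection{Extensions and kernels}
From now on, the choice of embedding of $P$ plays no role. Exchanging $v_1$ and $v_2$ if necessary, we may choose the phases $\phi_i$ of $Z(v_i)$ so that $\phi_1<\phi_2<\phi_1+1$. Let $\cA$ be the heart of objects with phases in $(\phi_2-1,\phi_2]$. We regard $M_1,M_2,M_3$ and $M(v_1-v_2)$ as moduli spaces of objects of $\cA$.

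The next lemma is a familiar consequence of \eqref{eq:image}; compare \cite{BMmmp,LLPZ}.

\begin{lemma}\label{lem:stable}
Let $E_1\in M_1$ and $E_2\in M_2$.
\begin{enumerate}
\item In any non-split extension $0\to E_1\to E\to E_2\to0$, the object $E$ is stable.
\item Any nonzero morphism $E_1\to E_2$ is surjective in $\cA$, and its kernel is stable.
\end{enumerate}
\end{lemma}
\begin{proof}
For a nonzero $F\in\cA$, write $Z(F)=r(F)Z(v_1)+d(F)Z(v_2)$ with integers $r(F),d(F)$. Then $r(F)\geq0$. If $r(F)=0$, then $F$ has phase $\phi_2$ and $d(F)\geq1$. For $r(F)>0$, the phase is a strictly increasing function of $d(F)/r(F)$. In particular $E_2$ is a simple object of $\cA$, and $E_1$ has no nonzero subobject with $r=0$.

Suppose that $r(F)=1$ and that $F$ has no nonzero subobject with $r=0$. A proper nonzero subobject $F'$ has $r(F')=1$, so $r(F/F')=0$ and $d(F')<d(F)$. Hence $F$ is stable. This applies to the kernel in (2). It also applies to $E$ in (1): a nonzero subobject with $r=0$ would meet $E_1$ trivially and map isomorphically to $E_2$, which would split the extension.
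\end{proof}

Put $B=M_1\times M_2$, and consider the closed subset
\[J=\{(E_1,E_2)\in B\mid\Hom(E_1,E_2)\neq0\}.\]

\begin{lemma}\label{lem:codim}
The codimension of $J$ in $B$ is at least $k+1\geq3$.
\end{lemma}
\begin{proof}
Let $J_0$ be an irreducible component of $J$. There is a smooth variety $Q$, generically finite and dominant over $J_0$, on which both universal families become untwisted families $\cE_1,\cE_2$. After shrinking $Q$, generic base change gives a morphism $\cE_1\to\cE_2$ which is nonzero on every fibre. By Lemma \ref{lem:stable}(2), its kernels define a morphism
\[Q\longrightarrow M(v_1-v_2)\times M_2\times M_1.\]
It is generically finite onto its image. By Lemma \ref{lem:additive}, the symplectic form $\sigma_{v_1-v_2}+\sigma_2-\sigma_1$ pulls back to zero. So $\dim Q$ is at most half the dimension of the target:
\[\dim J_0\leq(n_1+n_2-k-1)+n_2+n_1=\dim B-(k+1).\qedhere\]
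\end{proof}

\subsection{The Lagrangian correspondence}
Let $B^\circ=B\setminus J$. For $(E_1,E_2)\in B^\circ$, stability and Serre duality show that $\Ext^j(E_2,E_1)=0$ for $j\neq1$. Hence $\Ext^1(E_2,E_1)$ has dimension $(v_1,v_2)=k$. These spaces form a twisted vector bundle on $B^\circ$. Let
\[\pi:W\longrightarrow B^\circ\]
be its bundle of lines, an \'etale locally trivial $\PP^{k-1}$-bundle. By Lemma \ref{lem:stable}(1), sending an extension to its middle term defines a morphism $W\to M_3$.

\begin{proposition}\label{prop:W}
The morphism $W\to B^\circ\times M_3$ is a closed embedding, and its image is Lagrangian for $\sigma_1+\sigma_2-\sigma_3$. The analytic cohomology group $H^1(W,\cO_W)$ vanishes, and in $H^2(W,\CC)$ we have
\begin{equation}\label{eq:theta}
\theta_3(y)=\theta_1(y)+\theta_2(y)\qquad\text{for all }y\in P^\perp_\CC.
\end{equation}
\end{proposition}
\begin{proof}
\noindent{\it Step 1: the embedding.}
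Since $\pi$ is proper, it suffices to show that each fibre of $\pi$ embeds in $M_3$. Let
\[0\longrightarrow E_1\xrightarrow{\ i\ }E\xrightarrow{\ p\ }E_2\longrightarrow0\]
have class $\varepsilon\neq0$. As $\Hom(E_1,E_2)=0$, we have $\Hom(E_1,E)=\CC i$. So $E$ determines $\varepsilon$ up to a scalar, which proves injectivity.

The differential at $[\varepsilon]$ is induced by the composition
\[\Ext^1(E_2,E_1)\xrightarrow{\ i_*\ }\Ext^1(E_2,E)\xrightarrow{\ p^*\ }\Ext^1(E,E).\]
The kernel of $i_*$ is $\CC\varepsilon$. The map $p^*$ is injective, because $\Hom(E,E)\to\Hom(E_1,E)$ is surjective. Thus the differential is injective.

\smallskip
\noindent{\it Step 2: the Lagrangian property.}
Choose Brauer--Severi varieties over $M_1$ and $M_2$ on which the universal families become untwisted families $\cE_1,\cE_2$. Let $\widetilde W\to W$ be the pull-back of their product. It is a smooth projective surjection, so pull-back along it is injective on complex cohomology and on forms. The variety $\widetilde W$ is the projectivization of an untwisted bundle of $\Ext^1$-groups, and it carries a universal extension
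\[\cE_1\otimes\cO_{\widetilde W}(1)\longrightarrow\cE_3\longrightarrow\cE_2.\]
Lemma \ref{lem:additive} now gives \eqref{eq:theta} and shows that $W$ is isotropic. It is Lagrangian since, by \eqref{eq:n3},
\[\dim W=2n_1+2n_2+k-1=n_1+n_2+n_3.\]

\smallskip
\noindent{\it Step 3: the vanishing.}
We have $H^1(W,\cO)=H^1(B^\circ,\cO)$. By Scheja's theorem \cite{Scheja}, removing a closed analytic subset of codimension at least $c$ from a complex manifold does not change $H^j(\cO)$ for $j\leq c-2$. Lemma \ref{lem:codim} therefore gives $H^1(B^\circ,\cO)=H^1(B,\cO)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:link}}
\noindent{\it Step 1: the families.}
Let $D$ be a small polydisc centred at $[\omega_0]$ in the $20$-dimensional domain $\Omega_{P^\perp_\QQ}$, and choose a holomorphic lift $t\mapsto\omega_t\in P^\perp_\CC$ through $\omega_0$. The local Torelli theorem gives deformations $\cM_i\to D$ of $M_i$, with relative symplectic forms whose classes are
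\[[\sigma_{i,t}]=\theta_i(\omega_t).\]
Here we identify the cohomology of each fibre $M_{i,t}$ with that of $M_i$. The class $\ell_i$ is orthogonal to $\theta_i(P^\perp)$, so it stays of type $(1,1)$. After shrinking $D$, it is the class of a relatively ample line bundle. We equip
\[\cX=\cM_1\times_D\cM_2\times_D\cM_3\]
with the forms $\sigma_{1,t}+\sigma_{2,t}-\sigma_{3,t}$. By Proposition \ref{prop:W}, the submanifold $W$ satisfies conditions (1) and (2) of Proposition \ref{prop:slice}.

\smallskip
\noindent{\it Step 2: the cycles.}
Let $\Sigma\subset B$ be a smooth surface cut out by general members of a large multiple of $\ell_1+\ell_2$. By Lemma \ref{lem:codim}, it is disjoint from $J$. Its equations extend over $D$. After shrinking $D$, they define a smooth family of surfaces $\Sigma_D\subset\cM_1\times_D\cM_2$. Put $\cZ=\Sigma_D\times_D\cM_3$. Since $\pi$ is smooth and proper, the central fibre of $\cZ$ meets $W$ transversally in the compact manifold
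\[V_0=\pi^{-1}(\Sigma),\qquad\dim V_0=k+1.\]
Proposition \ref{prop:slice} gives deformations $V_t\subset M_{1,t}\times M_{2,t}\times M_{3,t}$ of $V_0$ for all $t$ in a smaller polydisc, again denoted by $D$. They are algebraic by Chow's theorem. For $i=1,2$, let $\zeta_{i,t}$ be the push-forward of $[V_t]\cdot\ell_3^{k-1}$ to $M_{i,t}\times M_{3,t}$. This is an algebraic class.

\smallskip
\noindent{\it Step 3: their classes.}
We can compute at $t=0$. Let $e>0$ be the degree of $\ell_3^{k-1}$ on a fibre of $\pi$. For $x,y\in P^\perp_\QQ$, equation \eqref{eq:theta} gives
\[\int\zeta_{i,t}\cdot\bigl(\theta_i(x)\otimes\theta_3(y)\bigr)=\int_{V_0}\theta_i(x)\,\theta_3(y)\,\ell_3^{k-1}=e\int_\Sigma\theta_i(x)\bigl(\theta_1(y)+\theta_2(y)\bigr).\]
The class of $\Sigma$ is a positive multiple of $(\ell_1+\ell_2)^{2n_1+2n_2-2}$. Let $\{i,j\}=\{1,2\}$. The term involving $\theta_j(y)$ contains the factor $\int_{M_i}\theta_i(x)\ell_i^{2n_i-1}$, which is zero by \eqref{eq:fujiki}. The term involving $\theta_i(y)$ is a positive multiple of $\int_{M_i}\theta_i(x)\theta_i(y)\ell_i^{2n_i-2}$. Using \eqref{eq:fujiki} again, we find $c_i\in\QQ_{>0}$ such that
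\begin{equation}\label{eq:class}
\int\zeta_{i,t}\cdot\bigl(\theta_i(x)\otimes\theta_3(y)\bigr)=c_i\,(x,y)\qquad\text{for all }x,y\in P^\perp_\QQ.
\end{equation}

\smallskip
\noindent{\it Step 4: the choice of a fibre.}
By Lemma \ref{lem:dense}, there are an isometric embedding $\iota:T(X)\to P^\perp_\QQ$ and a point $t\in D$ with $[\iota(\sigma_X)]=[\omega_t]$. Put $X_i=M_{i,t}$. Then $\theta_i\circ\iota$ is a Hodge isometry from $T(X)$ onto $T(X_i)$. By \eqref{eq:class} and Lemma \ref{lem:criterion}, the Hodge isometries
\[\theta_3\circ\theta_i^{-1}:T(X_i)\longrightarrow T(X_3),\qquad i=1,2,\]
are algebraic. Hence $X_1,X_2,X_3$ are pairwise linked.\qed

\subsection{Proof of Theorem \ref{thm:main}}
It suffices to show that $X$ and $Y$ are linked. A $K3$ surface $S$ is linked to $S^{[2]}$ by the universal subscheme, so we may assume that $n,m\geq2$.

By Witt's theorem, $f$ extends to an isometry $L(X)_\QQ\to L(Y)_\QQ$. Let $v=v_X$, and let $w$ be the preimage of $v_Y$. Then
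\[v,w\in N(X),\qquad v^2=2n-2,\qquad w^2=2m-2.\]
The space $N(X)_\RR$ has two positive directions, and its orthogonal group acts transitively on the vectors of square $2m-2$. The rational orthogonal group is dense in the real one. So, after replacing $w$ by its image under an element of $O(N(X))$, we may assume that $v$ and $w$ span a positive definite plane.

Choose a rational vector $z$ in this plane, proportional to neither $v$ nor $w$, with $(v,z)>0$ and $(w,z)>0$. Replacing $z$ by a multiple, we arrange that $z^2$ is an even integer and that $(v,z)$ and $(w,z)$ are integers greater than one. Then
\[P=\ZZ v\oplus\ZZ z,\qquad P'=\ZZ w\oplus\ZZ z\]
are lattices of the kind considered in this section. They need not be contained in $L(X)$. However, by Witt cancellation, the orthogonal complement of $P_\QQ$ in $L(X)_\QQ$ is isometric to the space $P^\perp_\QQ$ of Theorem \ref{thm:link}, and it contains $T(X)$. The same holds for $P'$.

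Applying Theorem \ref{thm:link} to $P$ and to $P'$, we obtain linked pairs $(X_1,X_2)$ and $(Y_1,Y_2)$. All four transcendental lattices are Hodge isometric to $T(X)$, and
\[\dim X_1=2n,\qquad\dim X_2=\dim Y_2=z^2+2,\qquad\dim Y_1=2m.\]
By Theorem \ref{thm:markman}, the pairs $(X,X_1)$, $(X_2,Y_2)$ and $(Y_1,Y)$ are linked too. Hence $X$ and $Y$ are linked, and $f$ is algebraic. The reformulation in terms of $H^4(X\times Y,\QQ)$ is Lemma \ref{lem:criterion}.\qed

\section{Proofs of the applications}

\subsection{Products}
The following lemma goes back to Markman and Charles--Markman \cite{CM}; compare also \cite[Section 4]{FF}. We recall the argument.

\begin{lemma}\label{lem:generate}
Let $X$ be a variety of $K3^{[n]}$-type. The algebra $H^*(X,\QQ)$ is generated by algebraic classes and by the images of $T(X)$ under algebraic correspondences.
\end{lemma}
\begin{proof}
We may assume that $n\geq2$. Let $M$ be a smooth projective moduli space of stable sheaves on a $K3$ surface, with primitive Mukai vector $v$ of square $2n-2$. The Mukai vector of a possibly twisted universal sheaf is a class
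\[u=\sum_ju_j,\qquad u_j\in\tL\otimes H^{2j}(M,\QQ),\qquad u_0=v.\]
We multiply it by the exponential of a class in $H^2(M,\QQ)$ so that $(v,u_1)=0$. Then $u_1$ is the tensor of the Mukai isomorphism $v^\perp_\QQ\cong H^2(M,\QQ)$. By \cite{MGen}, the classes $(y,u_j)$ with $y\in\tL_\QQ=\QQ v\oplus v^\perp_\QQ$ generate $H^*(M,\QQ)$. Put
\[\gamma=\sum_{i,j}(-1)^i(u_i,u_j)\in H^*(M\times M,\QQ).\]
It follows that $H^*(M,\QQ)$ is generated by the second K\"unneth factors of the components of $\gamma$ in $H^0\otimes H^*$ and $H^2\otimes H^*$. This property is preserved by parallel transport.

Let $E$ be the relative $\Ext^1$-sheaf on $M\times M$ and let $\kappa(E)=\ch(E)\exp(-c_1(E)/\operatorname{rk}E)$. Grothendieck--Riemann--Roch gives $\gamma=\kappa(E)-\ch(\cO_\Delta)$. Markman \cite{MBB} showed that, for a suitable $M$ and a suitable deformation from $M$ to $X$, the class $\kappa(E)$ is transported to the $\kappa$-class of a twisted coherent sheaf on $X\times X$. So the transport of $\gamma$ is algebraic, and so are its K\"unneth components. Those in $H^0\otimes H^{2j}$ give algebraic classes on $X$. Those in $H^2\otimes H^{2j}$, multiplied by $h^{2n-2}\otimes1$ for an ample class $h$, give algebraic maps $H^2(X,\QQ)\to H^{2j}(X,\QQ)$ whose images contain the remaining generators. Since $H^2(X,\QQ)=\NS(X)_\QQ\oplus T(X)$, the lemma follows.
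\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:products}]
Put $T=T(X_1)$. By Theorem \ref{thm:main} and Lemma \ref{lem:generate}, the cohomology of $X_1\times\dots\times X_r$ is spanned by the images of finitely many tensor powers $T^{\otimes a}\subset H^{2a}(X_1^a,\QQ)$ under algebraic correspondences. Polarizable Hodge structures form a semisimple category. Hence every Hodge class on the product is a sum of images of Hodge classes in the $T^{\otimes a}$. This proves (1).

For (2) we follow the argument for $K3$ surfaces in \cite{RM}. Suppose that $K=\End_{\mathrm{Hdg}}T$ is a CM field. By Zarhin \cite{Zarhin}, the Hodge group of $T$ is the unitary group of $T$ over $K$. Over $\CC$, this is a product of general linear groups, acting on the sum of their standard representations and the duals. By classical invariant theory, the Hodge classes in $T^{\otimes a}$ are spanned by permutations of products of Hodge classes in $T^{\otimes2}$. The latter correspond to the elements of $K$. A CM field is spanned over $\QQ$ by its elements $x$ with $x\bar x=1$. These act as Hodge isometries, so they are algebraic.
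\end{proof}

\subsection{Similarities}
We combine Theorem \ref{thm:main} with the fixed loci of natural symplectic automorphisms of Hilbert schemes; see \cite{KMO} for their full description in the case of involutions.

\begin{lemma}\label{lem:fixed}
Let $p\in\{2,3\}$, and let $X$ be a variety of $K3^{[n]}$-type such that $T(X)$ embeds isometrically in $\Lambda_p\otimes\QQ$. Then there are a variety $F$ of $K3^{[b]}$-type, for some $b$, and an algebraic Hodge similarity $T(X)\to T(F)$ of multiplier $p$.
\end{lemma}
\begin{proof}
Let $S$ be a projective $K3$ surface with a symplectic automorphism $g$ of order $p$. It has $8$ fixed points for $p=2$ and $6$ for $p=3$, and $H^2(S,\ZZ)^g\oplus U\cong\Lambda_p$; see \cite{Nikulin,GS}. The minimal resolution $S'$ of $S/\langle g\rangle$ is a $K3$ surface.

\smallskip
\noindent{\it Step 1: the choice of dimension.}
The orthogonal complement of $T(X)$ in $\Lambda_p\otimes\QQ$ contains a positive vector. After scaling, its square is $2a-2$ for an integer $a\geq2p$. The summand $U$ contains a vector of the same square. By Witt's theorem, $T(X)$ therefore embeds in
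\[V:=H^2(S,\QQ)^g\oplus\langle2-2a\rangle=H^2(S^{[a]},\QQ)^g.\]

\smallskip
\noindent{\it Step 2: a fixed component.}
Write $a=pb+j$ with $0\leq j<p$, and choose $j$ fixed points of $g$. Consider the reduced subschemes of $S$ consisting of these points and $b$ free orbits. They form an open subset of the fixed locus of $g$ on $S^{[a]}$. Its closure $F_0$ is a connected component of the fixed locus, so it is smooth and symplectic. It is birational to $S'^{[b]}$. Hence it is a hyper-K\"ahler variety, and it is of $K3^{[b]}$-type by \cite{HuyBasic}.

The action of $g$ extends to the universal deformation of $S^{[a]}$. The period map identifies the fixed locus of its base with an open subset $D\subset\Omega_V$. Over $D$ we obtain manifolds $X_t$ with a symplectic automorphism, and components $F_t\subset X_t$ of the fixed loci which deform $F_0$.

\smallskip
\noindent{\it Step 3: the multiplier.}
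Let $\mathrm{res}:V\to H^2(F_0,\QQ)$ be the restriction map. For $t\in D$ it sends $\sigma_{X_t}$ to a symplectic form on $F_t$. Thus $q\circ\mathrm{res}$ vanishes on an open subset of the quadric of $V$, and so $q\circ\mathrm{res}=\mu q$ for some $\mu\in\QQ$.

Let $\sigma_S$ be the pull-back of $\sigma_{S'}$, and let $\sigma$ be the induced form on $S^{[a]}$. Its restriction to $F_0$ is $p$ times the form induced by $\sigma_{S'}$ on $S'^{[b]}$. Birational maps preserve the BBF form, so
\[q(\sigma,\bar\sigma)=\int_S\sigma_S\bar\sigma_S=p\int_{S'}\sigma_{S'}\bar\sigma_{S'},\qquad q(\mathrm{res}\,\sigma,\mathrm{res}\,\bar\sigma)=p^2\int_{S'}\sigma_{S'}\bar\sigma_{S'}.\]
Therefore $\mu=p$.

\smallskip
\noindent{\it Step 4: conclusion.}
By Lemma \ref{lem:dense}, there are $t\in D$ and an isometric embedding $\iota:T(X)\to V$ such that $[\iota(\sigma_X)]$ is the period of $X_t$. The orthogonal complement of $\iota(T(X))$ in $V$ contains a positive class. So $X_t$ is projective by Huybrechts' criterion \cite{HuyBasic}, and so is $F=F_t$. The Hodge isometry $\iota:T(X)\to T(X_t)$ is algebraic by Theorem \ref{thm:main}. Its composition with the restriction to $F$ is the required similarity.
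\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:similarity}]
A Hodge similarity $T(X)\to T(Y)$ of multiplier $p$ is the composition of the similarity of Lemma \ref{lem:fixed} with a Hodge isometry $T(F)\to T(Y)$. It is therefore algebraic by Theorem \ref{thm:main}.

By the Hasse--Minkowski theorem, a nondegenerate rational quadratic space embeds in another one whenever it does so over $\RR$ and the codimension is at least three. The lattices $\Lambda_2$ and $\Lambda_3$ have signatures $(4,12)$ and $(4,8)$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:RM}]
Write $K=\QQ(\sqrt d)$. The only Hodge classes on $S\times S$ in question are those in $T(S)\otimes T(S)$, so we must show that $\sqrt d$ is algebraic. The totally real field $K$ acts by self-adjoint operators \cite{Zarhin}. Hence $\sqrt d$ is a Hodge similarity of multiplier $d$. For $d=2,3$ we apply Theorem \ref{thm:similarity}. For $d=6$ we have $\dim T(S)\leq8$. We factor $\sqrt6$ as the similarity $T(S)\to T(F)$ of multiplier $2$ from Lemma \ref{lem:fixed}, followed by a Hodge similarity $T(F)\to T(S)$ of multiplier $3$. The second map is algebraic by Theorem \ref{thm:similarity}.
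\end{proof}

\end{document}
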